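\documentclass[a4paper,11pt,reqno]{article}
\usepackage{geometry}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\setenumerate[1]{label=(\arabic*)}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\Kar}{\mathrm{Kar}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Bord}{\mathrm{Bord}}
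\newcommand{\sm}{\mathrm{sm}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\Fin}{\mathrm{Fin}_*}
\newcommand{\id}{\mathrm{id}}
\newcommand{\hq}{/\!\!/}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\End}{End}

\title{The cobordism hypothesis for topological manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize, by a lifting condition on globes, the functors of $(\infty,n)$-categories that become equivalences once idempotents are split in every dimension. We show that the functor from framed smooth bordisms to framed topological bordisms has this property exactly when $n\neq 4$. We then prove that topological bordism categories are local in the tangential structure. Together, these results classify fully extended field theories on topological manifolds. For $n\neq 4$ and an idempotent complete target, the action of $O(n)$ on framed smooth theories extends to $\Top(n)$, and theories on topological manifolds are its homotopy fixed points. Neither hypothesis can be removed.
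\end{abstract}

\section*{Introduction}

An equivalence of higher categories can be recognized one globe at a time. For complicial sets this is proved in \cite{Lou22}, where it is used to establish the dualities that reverse the direction of cells. In the presence of adjoints, such discrete symmetries are expected to become continuous \cite{Lur09,Dagger}. The basic instance is the cobordism hypothesis of Baez, Dolan and Lurie \cite{BD,Lur09}. It identifies fully dualizable objects with field theories on framed smooth $n$-manifolds. The group $O(n)$ therefore acts on these objects, and the theories defined on all smooth manifolds are the homotopy fixed points.

In \cite[Remark 2.4.30]{Lur09}, Lurie explains that the same picture holds for piecewise linear manifolds and the group $PL(n)$. He leaves open the case of topological manifolds of dimension $n\geq 4$. The difficulty is that some topological $4$-manifolds have no handle decomposition, and they occur as cells of the bordism category for every $n\geq4$. The aim of this paper is to settle this case.

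The idea is easiest to see on an example. Let $W$ be the complement of an open ball in Freedman's manifold $E_8\# E_8$. It is not smoothable, but $W\times\Rb$ is. A smooth approximation of the projection to $\Rb$ has a regular fibre $Y$, which is a smooth $4$-manifold. For $L$ large, $Y$ cuts $W\times[-L,L]$ into two bordisms
$$W\xrightarrow{\;u\;}Y\xrightarrow{\;v\;}W,\qquad vu\simeq \id_W .$$
So the cell $W$ is a \emph{retract} of a smooth cell. For a cell of higher codimension, the relation $vu\simeq\id$ is in turn replaced by a retraction, and so on up to dimension $n$. We then say that $W$ is \emph{dominated} by $Y$.

We call a functor a \emph{Morita equivalence} if cells with given boundary lift up to domination in dimensions less than $n$, and lift uniquely in dimension $n$. We call an $(\infty,n)$-category \emph{Karoubian} if its hom-categories are Karoubian and if it has all absolute colimits for this enrichment. For $n=1$, this means that idempotents split.

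\begin{introthm}[\ref{theo:morita}]\label{intro:A}
Every $(\infty,n)$-category $C$ has a Karoubian envelope $C\to C^\natural$. A functor induces an equivalence of envelopes if and only if it is a Morita equivalence.
\end{introthm}

In particular, passing to the envelope does not change the spaces of $n$-cells with given boundary, which is where the invariants of $n$-manifolds live. Let $\Bord_n^{\sm}$ and $\Bord_n^{\tp}$ be the $(\infty,n)$-categories of framed smooth and of framed topological bordisms.

\begin{introthm}[\ref{theo:comparison}, \ref{prop:four}, \ref{prop:incomplete}]\label{intro:B}
The functor $\Bord_n^{\sm}\to\Bord_n^{\tp}$ is a Morita equivalence if and only if $n\neq4$. For $n\geq 4$ it admits no retraction.
\end{introthm}

Let $\Top(n)$ be the group of homeomorphisms of $\Rb^n$ fixing the origin, and let $P\to X$ be a principal $\Top(n)$-bundle over a CW complex. We denote by $\Bord_n^X$ the $(\infty,n)$-category of topological bordisms with the corresponding tangential structure. For a symmetric monoidal $(\infty,n)$-category $C$, we set
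$$\mathcal Z(C):=\Map^\otimes(\Bord_n^{\sm},C).$$
Our main result is the following.

\begin{introthm}[\ref{theo:main}]\label{intro:C}
Let $n\neq4$ and let $C$ be a Karoubian symmetric monoidal $(\infty,n)$-category. The action of $O(n)$ on $\mathcal Z(C)$ extends, naturally in $C$, to an action of $\Top(n)$. For every $P\to X$ there is a natural equivalence
$$\Map^\otimes(\Bord_n^X,C)\simeq \Map_{\Top(n)}(P,\mathcal Z(C)).$$
\end{introthm}

The framed smooth cobordism hypothesis \cite[Theorem 2.4.6]{Lur09} states that evaluation at the point is an equivalence from $\mathcal Z(C)$ to the space of fully dualizable objects of $C$. It turns theorem \ref{intro:C} into the cobordism hypothesis for topological manifolds.

\begin{introcor}\label{intro:D}
Under the same hypotheses, $\Top(n)$ acts on the space of fully dualizable objects of $C$. The fully extended field theories defined on all topological $n$-manifolds, with values in $C$, are the homotopy fixed points of this action.
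\end{introcor}

By theorem \ref{intro:B}, already the framed statement is false for $n=4$, and it is false for every $n\geq 5$ if arbitrary targets are allowed.

Our notion of domination is the condensation of Gaiotto and Johnson-Freyd \cite{GJF}, who also explained its relation with absolute colimits. Treating a manifold over $\Rb$ as a summand of a compact manifold is a classical idea in the theory of ends and in projective surgery \cite{PR}. The closest earlier result on topological bordism categories is the computation of their classifying spaces, in dimensions other than $4$, by Gomez-Lopez and Kupers \cite{GLK}. It concerns invertible field theories. For smooth manifolds, locality in the tangential structure is a theorem of Grady and Pavlov \cite{GP1}, from whom we take the method of stalks and necklaces. In the topological case Sard's theorem is not available, and the hypersurfaces along which we cut have to be constructed.

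\subsubsection*{Organisation of the paper}

The first section gathers the results that we quote, and defines the bordism categories.

The second section is purely categorical, and proves theorem \ref{intro:A}.

In the third section we compare smooth and topological framed bordisms, and prove theorem \ref{intro:B}.

In the fourth section we cut families of topological manifolds into small pieces. This gives locality in every dimension, and then theorem \ref{intro:C}.

The appendix checks the Segal conditions for our model.

\subsubsection*{Warning}

The text \cite{Lur09} presents its proof of the smooth cobordism hypothesis as a detailed sketch, and another proof is proposed in \cite{GP2}. Theorems \ref{intro:A}, \ref{intro:B} and \ref{intro:C} do not use this statement. It enters only in corollary \ref{intro:D}.

\tableofcontents

\section{Bordism categories}

\subsection{Higher categories and sheaves}

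From now on, \emph{$m$-category} means $(\infty,m)$-category, and $\Cat_m$ is the $\infty$-category of small $m$-categories. We view them either as categories enriched in $\Cat_{m-1}$ or as complete $m$-fold Segal spaces \cite{GH,Hau}. By \cite{Lou24}, complicial sets give the same theory. The completion of an $m$-fold Segal space is surjective on objects, and its hom-categories are the completions of the original ones.

A symmetric monoidal $n$-category is a particular diagram of spaces on $\Fin\times(\Delta^{op})^n$. A map of such diagrams is a \emph{Segal equivalence} if it is inverted by $\Map(-,Q)$ whenever $Q$ satisfies the Segal condition in each of the $n+1$ variables. We use the same term for diagrams on $\Fin$ or on $\Delta^{op}$. If a map is a Segal equivalence in one variable for each value of the others, then it is a Segal equivalence, since mapping spaces of diagrams are ends.

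Our moduli spaces will be sheaves of sets on the site of smooth manifolds without boundary. Such a sheaf $F$ has a homotopy type $|F|$, the realization of the simplicial set of its values on affine simplices. We use the following facts.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} The functor $|-|$ extends to sheaves of spaces as the left adjoint of the constant sheaf functor, and it preserves finite products. Equivalences of sheaves of spaces are detected on stalks \cite{BBP,ADH}.
\item\label{S2} An inclusion $F\subset F'$ is a weak equivalence if it has the following property. Let $Y\subset S$ be closed with relatively compact complement, and let $e\in F'(S)$ lie in $F$ near $Y$. Then $e$ is concordant, relative to a neighbourhood of $Y$, to an element of $F(S)$ \cite[Proposition 2.18 and its proof]{MW}.
\item\label{S3} The functor $|-|$ sends pullbacks along a map with the concordance lifting property to homotopy pullbacks \cite[Appendix A]{MW}.
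\end{enumerate}

\begin{lemma}\label{lemma:stalks}
Let $K\to K'$ be a map of diagrams of sheaves of sets, indexed by $\Delta^{op}$ or by $\Fin$. If it is a Segal equivalence on every stalk, then $|K|\to|K'|$ is a Segal equivalence.
\end{lemma}
\begin{proof}
The Segal condition is expressed by finite limits. A stalk functor and its right adjoint therefore both preserve Segal objects, so the stalk functor commutes with the Segal localization. By \ref{S1}, the map is a Segal equivalence of diagrams of sheaves of spaces. The constant sheaf functor preserves Segal objects, so its left adjoint preserves Segal equivalences.
\end{proof}

\subsection{Results on topological manifolds}

A \emph{submersion} is a map which is locally a projection $\Rb^r\times V\to V$. A map $g:M\to\Rb^r$ is \emph{transverse to $z$} if $N:=g^{-1}(z)$ is a manifold and we are given the germ, along $N\times\{z\}$, of an open embedding $N\times\Rb^r\to M$ on which $g$ is the projection. A \emph{framing} is a trivialization of the tangent microbundle. A \emph{smooth framing} is a smooth such trivialization; up to a contractible choice, it is a trivialization of the tangent vector bundle.

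\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} \emph{Transversality} \cite[Essay III, \S1]{KS}, \cite{Qui}, \cite[\S9.5]{FQ}. Let $C$ and $D$ be closed subsets of a manifold $M$ of any dimension, and let $g:M\to\Rb^r$ be transverse to $z$ near $C$. An arbitrarily small homotopy makes $g$ transverse to $z$ near $C\cup D$. It is constant outside a given neighbourhood of $D\cap g^{-1}(z)$, and changes neither the map nor the product neighbourhood near $C$.
\item\label{T2} \emph{Product charts} \cite[Essay II, \S1]{KS}, \cite[\S6]{Sie}. Let $M\to S$ be a submersion. Every compact subset of a fibre $M_s$ has a neighbourhood $U\subset M_s$ whose inclusion extends to an open embedding $U\times V\to M$ over a neighbourhood $V$ of $s$. This chart can be chosen to agree with a given one near a compact subset. Proper submersions are fibre bundles.
\item\label{T3} \emph{Smoothing theory} \cite[Essay V, \S2]{KS}. Let $M$ be a manifold without boundary of dimension $n\neq4$, with a smooth structure near a closed subset $C$. The space of smooth structures on $M$ relative to $C$ is equivalent to the space of lifts of $M\to B\Top(n)$ to $BO(n)$ relative to $C$.
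\end{enumerate}
A framing is a lift of $M\to B\Top(n)$ to the point. So \ref{T3} shows that, relative to $C$, the space of pairs consisting of a smooth structure and a smooth framing is equivalent to the space of topological framings.

\subsection{The model}

We use the usual construction \cite{Lur09,CS}, in the version where manifolds are products near the cuts. Let $\zeta$ be an $\Rb^n$-bundle with zero section over a space $X$.

\begin{definition}
A \emph{family} over a smooth manifold $S$ consists of:
\begin{enumerate}
\item an open set $O\subset S\times\Rb^n$;
\item a subspace $M\subset O\times\Rb^\infty$, proper over $O$, such that $\pi:M\to S$ is a submersion with $n$-dimensional fibres;
\item a map of microbundles from the vertical tangent microbundle of $\pi$ to $\zeta$.
\end{enumerate}
We write $x_1,\dots,x_n$ for the coordinates of $\Rb^n$, and $w_1,w_2,\dots$ for those of $\Rb^\infty$.

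The family is \emph{$l$-cylindrical} at a point of $O$ if, over some neighbourhood $V\times V'\subset(S\times\Rb^{l-1})\times\Rb^{n-l+1}$ of this point, the set $M$ has the form $N\times V'$, where $N\to S$ is a submersion. We call $N$ the \emph{cross-section}. This is an open condition, and $l$-cylindrical implies $(l+1)$-cylindrical.
\end{definition}

\begin{construction}
Let $p=(p_1,\dots,p_n)$. A \emph{grid} of degree $p$ over $S$ is a collection of smooth functions $t^l_0\leq\dots\leq t^l_{p_l}$ on $S$, for $1\le l\le n$. Its \emph{box} $B\subset S\times\Rb^n$ has fibres $B_s=\prod_l[t^l_0(s),t^l_{p_l}(s)]$. We write $B_{s,<l}$, $B_{s,>l}$, and so on, for the partial products. The \emph{$l$-cuts} are the subsets $\{x_l=t^l_i\}$ of $B$.

An element of $T^X_{\langle m\rangle,p}(S)$ consists of a grid of degree $p$, the germ along its box of a family which is $l$-cylindrical on the $l$-cuts for all $l$, and a locally constant labelling of this germ by $\{1,\dots,m\}$. Simplicial operators delete or repeat cuts and restrict the germ. Maps of $\Fin$ change the labels, and discard the part whose label is sent to the base point. This is a diagram of sheaves on $\Fin\times(\Delta^{op})^n$.

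When $X$ is a point we write $T^{\tp}$. The smooth families with smooth framings form a subdiagram $T^{\sm}\subset T^{\tp}$. The group $\Top(n)$ acts on $T^{\tp}$ by changing framings, and $O(n)$ preserves $T^{\sm}$.
\end{construction}

\begin{prop}\label{prop:cells}
The diagram $|T^X|$ is a symmetric monoidal $n$-fold Segal space. For $j\leq n$, its space of $j$-cells with a given boundary is
$$\coprod_W \mathrm{Str}_\partial(W)\hq\mathrm{Homeo}_\partial(W).$$
Here $W$ runs over the compact $j$-manifolds with the given collared boundary, and $\mathrm{Str}_\partial(W)$ is the space of bundle maps $\tau W\oplus\Rb^{n-j}\to\zeta$ extending the given one. Composition is gluing, and identities are cylinders. The analogous statements hold for $|T^{\sm}|$.
\end{prop}

The proof is given in appendix \ref{appendix}. We denote the completions by $\Bord^X_n$, $\Bord_n^{\tp}$ and $\Bord_n^{\sm}$, and the comparison functor by
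$$F:\Bord_n^{\sm}\to\Bord_n^{\tp}.$$

\section{About globes, retracts and absolute colimits}

\subsection{Morita equivalences}

\begin{definition}
Let $x$ and $y$ be objects of an $m$-category $C$. We define by induction on $m$ the relation \emph{$x$ is dominated by $y$}, written $x\preceq y$. For $m=0$ it means $x\simeq y$. For $m>0$ it means that there are $u:x\to y$ and $v:y\to x$ such that $\id_x\preceq vu$ in the $(m-1)$-category $C(x,x)$.
\end{definition}

\begin{definition}
A map of $0$-categories is a \emph{Morita equivalence} if it is an equivalence. For $m>0$, a functor $G:A\to B$ of $m$-categories is \emph{dominant} if every object of $B$ is dominated by an object $Ga$. It is a \emph{Morita equivalence} if it is dominant and induces Morita equivalences on all hom-categories.
\end{definition}

Unfolding the induction gives a lifting condition on globes. Fix the boundary of a $j$-cell in $A$. If $j<m$, every $j$-cell of $B$ with this boundary must be dominated by the image of a $j$-cell of $A$ with this boundary. If $j=m$, the two spaces of cells must be equivalent. With $\simeq$ in place of $\preceq$, this is the globular characterization of equivalences of \cite{Lou22}.

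\begin{lemma}\label{lemma:preorder}
Domination is a preorder. It is preserved by all functors and reflected by Morita equivalences. Morita equivalences are stable under finite products.
\end{lemma}
\begin{proof}
We argue by induction on $m$. Reflexivity and preservation by functors are immediate. So is the fact that domination in a product is checked in each factor, which gives the last assertion.

Suppose that $x\preceq y$ by means of $(u,v)$ and $y\preceq z$ by means of $(u',v')$. Whiskering gives $\id_x\preceq vu\preceq vv'u'u$, so $x\preceq z$.

Let $G$ be a Morita equivalence, and suppose that $Gx\preceq Gy$ by means of $(u,v)$. Choose $u'$ and $v'$ with $u\preceq Gu'$ and $v\preceq Gv'$. Then $G(\id_x)\preceq vu\preceq G(v'u')$. By induction, $\id_x\preceq v'u'$.
\end{proof}

The internal hom makes $\Cat_m$, and hence $\Fun([1],\Cat_m)$, an $(m+1)$-category.

\begin{lemma}\label{lemma:closed}
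Suppose that $\epsilon\preceq\delta$ in $\Fun([1],\Cat_m)$. If $\delta$ is a Morita equivalence, so is $\epsilon$.
\end{lemma}
\begin{proof}
For $m=0$, this says that a retract of an equivalence is an equivalence. Let $m>0$. Write $\epsilon:E\to R$, and choose $u:\epsilon\to\delta$ and $v:\delta\to\epsilon$ with $\id_\epsilon\preceq vu$.

Let $z$ be an object of $R$. There is an object $e$ with $uz\preceq\delta e$. Then $z\preceq vuz\preceq v\delta e\simeq\epsilon ve$. So $\epsilon$ is dominant.

Now choose $i:\id_\epsilon\to vu$ and $r:vu\to\id_\epsilon$ such that $\id\preceq ri$ in the $(m-1)$-category $\End(\id_\epsilon)$. Fix objects $a,b$ of $E$. Let $\epsilon'$ be the functor induced by $\epsilon$ on the hom from $a$ to $b$, and $\delta'$ the functor induced by $\delta$ on the hom from $ua$ to $ub$. The map $u$ induces $u':\epsilon'\to\delta'$, and the formula $h\mapsto r_b\circ v(h)\circ i_a$ defines $v':\delta'\to\epsilon'$. By naturality of $r$, the composite $v'u'$ is $h\mapsto h\circ(ri)_a$. It is therefore the image of $ri$ under the functor
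$$\End(\id_\epsilon)\to\End(\epsilon'),\qquad \gamma\mapsto(-\circ\gamma_a).$$
This functor preserves identities, so $\id_{\epsilon'}\preceq v'u'$. Hence $\epsilon'\preceq\delta'$, and $\epsilon'$ is a Morita equivalence by induction.
\end{proof}

\subsection{A criterion to be an equivalence of envelopes}

Let $\mathcal V$ be a presentable cartesian closed $\infty$-category. We recall some facts on enriched presheaves \cite{Hin,Hei,BM}. A small $\mathcal V$-category $A$ embeds fully faithfully in its free cocompletion $\mathcal P(A)$. A functor $G:A\to B$ induces an enriched adjunction $G_!\dashv G^*$, in which $G^*$ preserves weighted colimits and $G_!$ is given by the usual coend. If $G$ is fully faithful, so is $G_!$.

A presheaf is \emph{atomic} if the enriched functor that it corepresents preserves weighted colimits. The category $A$ is \emph{Cauchy complete} if all atomic presheaves are representable, that is, if $A$ has all absolute colimits.

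By \cite{BM}, the functor $\mathcal P$ is left adjoint to the functor which takes atomic objects. Let $\bar A\subset\mathcal P(A)$ be the subcategory of atomic objects. The induced functor $\mathcal P(\bar A)\to\mathcal P(A)$ is fully faithful and has a section, so it is an equivalence. Thus $A\mapsto\bar A$ is a localization onto the Cauchy complete categories, and it inverts $G$ exactly when $G_!$ is an equivalence.

\begin{definition}
Every $0$-category is \emph{Karoubian}. Let $\Kar_{m-1}$ be the $\infty$-category of Karoubian $(m-1)$-categories. An $m$-category is \emph{Karoubian} if its hom-categories are Karoubian and if it is Cauchy complete as a $\Kar_{m-1}$-category.
\end{definition}

This definition makes sense by the case $m-1$ of the next theorem.

\begin{theorem}\label{theo:morita}
The inclusion $\Kar_m\subset\Cat_m$ has an accessible left adjoint $C\mapsto C^\natural$ which preserves finite products. It inverts exactly the Morita equivalences. In particular, $\Kar_m$ is presentable and cartesian closed, and $C\to C^\natural$ is a Morita equivalence.
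\end{theorem}
\begin{proof}
The case $m=0$ is trivial. Assume the result for $m-1$, and set $\mathcal V:=\Kar_{m-1}$. It is an exponential ideal in $\Cat_{m-1}$. Applying $(-)^\natural$ to hom-categories and completing gives a localization $A\mapsto A'$ of $\Cat_m$ onto $\mathcal V$-categories \cite{GH}. Its unit is surjective on objects and is a Morita equivalence. We follow it by Cauchy completion, and obtain the left adjoint.

By the induction hypothesis and lemma \ref{lemma:preorder}, a functor $G$ is a Morita equivalence if and only if $G'$ is fully faithful and dominant. If $G'_!$ is an equivalence, then $G'$ is fully faithful. So we have to show that a fully faithful $\mathcal V$-functor $G:A\to B$ is dominant if and only if $G_!$ is an equivalence. The second condition says that the counit on representable presheaves
$$\epsilon_{c,b}:\int^{a\in A}B(Ga,b)\times B(c,Ga)\longrightarrow B(c,b)$$
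is an equivalence for all $b$ and $c$. The coend is taken in $\mathcal V$.

Suppose that $G$ is dominant, and fix $c$. The assignment $b\mapsto\epsilon_{c,b}$ is a functor of $m$-categories $B\to\Fun([1],\Cat_{m-1})$. It sends each $Ga$ to an equivalence. By lemma \ref{lemma:closed}, each $\epsilon_{c,b}$ is a Morita equivalence between Karoubian $(m-1)$-categories, and hence an equivalence.

Conversely, suppose that $\epsilon_{b,b}$ is an equivalence. Its source is the envelope of the same coend taken in $\Cat_{m-1}$. Every object of the latter is represented by a pair $(v,u)$. So $\id_b$ is dominated by some composite $vu$ through an object $Ga$, which means that $b\preceq Ga$.

The product of two units is a Morita equivalence with Karoubian target, so $(-)^\natural$ preserves finite products.

It remains to prove accessibility. A domination is witnessed by finitely many cells. Being a Morita equivalence thus asks that finitely many maps of spaces, built from $G$ by finite limits of spaces of cells, be equivalences or be surjective on components. These conditions define an accessible subcategory of the category of arrows, closed under filtered colimits \cite[\S5.4]{HTT}. The localization is therefore generated by a set of maps.
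\end{proof}

\begin{cor}\label{cor:monoidal}
The envelope of a symmetric monoidal $m$-category is symmetric monoidal, and so is the unit. If $A\to B$ is a symmetric monoidal Morita equivalence and $C$ is Karoubian, then $\Map^\otimes(B,C)\to\Map^\otimes(A,C)$ is an equivalence.
\end{cor}
\begin{proof}
A localization which preserves finite products induces a localization on commutative monoids, computed on underlying objects.
\end{proof}

\section{Application I: Smooth and topological framed bordisms}

\subsection{Slices}

This subsection is devoted to the following result.

\begin{theorem}\label{theo:comparison}
For $n\neq 4$, the functor $F:\Bord_n^{\sm}\to\Bord_n^{\tp}$ is a Morita equivalence.
\end{theorem}

\begin{definition}
Let $W$ be a framed topological $j$-cell, and let $m:=n-j$. We give $W\times\Rb^m$ the associated translation invariant framing. Let $g:W\times\Rb^m\to\Rb^m$ be a map which is transverse to $0$ and at bounded distance from the projection. Assume that the map and its product neighbourhood are the standard ones near $\partial W\times\Rb^m$.

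Then $Y:=g^{-1}(0)$ is a compact manifold with the same boundary as $W$, and its product neighbourhood gives it a framing. So $Y$ is a $j$-cell parallel to $W$. We call it a \emph{slice} of $W$.
\end{definition}

\begin{lemma}\label{lemma:slice}
A cell is dominated by each of its slices.
\end{lemma}
\begin{proof}
We argue by induction on $m$. For $m=0$ we have $Y=W$. Let $m>0$. Write $t$ for the first coordinate of $\Rb^m$, and $g=(g_1,g')$ with $g'$ valued in $\Rb^{m-1}$.

Choose $L$ large. By linear interpolation, we may assume that $g$ is the projection for $|t|\geq L-1$, without changing $g$ near its zero set or creating new zeros. The map $g'$ is transverse to $0$ near $Y$, near the boundary, and for $|t|>L-1$. We use \ref{T1} to make it transverse everywhere, keeping it fixed near $Y$, near the boundary and near $\{|t|\geq L\}$. Since $g$ is proper, $|g|$ is bounded below outside any neighbourhood of $Y$. A small enough change therefore creates no new zero of $g$.

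The cell $W_1:=W\times[-L,L]$ is the identity of $W$. The zero set $Y_1$ of $g'$ in $W_1\times\Rb^{m-1}$ is a slice of $W_1$, so $\id_W\preceq Y_1$ by induction. The function $g_1$ on $Y_1$ is transverse to $0$, with zero set $Y$. It is negative on the incoming copy of $W$ and positive on the outgoing one. The framed bordisms
$$u:=Y_1\cap\{g_1\leq0\}:W\to Y,\qquad v:=Y_1\cap\{g_1\geq0\}:Y\to W$$
thus satisfy $vu\simeq Y_1$. Hence $W\preceq Y$.
\end{proof}

\begin{proof}[Proof of theorem \ref{theo:comparison}]
Fix the boundary of a smooth framed $j$-cell, and let $W$ be a framed topological $j$-cell with this boundary.

Suppose that $j=n$. By proposition \ref{prop:cells}, the homotopy fibre over $W$ of the map on $n$-cells is a space of triples, relative to the boundary. A triple consists of a smooth structure, a smooth framing, and a homotopy from this framing to the given one. This space is contractible by \ref{T3}.

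Suppose that $j<n$. We apply \ref{T3} to the framed $n$-manifold $W\times\Rb^{n-j}$. It has a smooth structure which extends the given one near the boundary, and for which the framing is homotopic, relative to the boundary, to a smooth framing. Approximate the projection to $\Rb^{n-j}$, relative to the boundary, by a smooth map having $0$ as a regular value. Its zero set is a slice of $W$, and is equivalent to the image of a smooth cell. We conclude with lemma \ref{lemma:slice}.
\end{proof}

\subsection{Two counterexamples}

\begin{prop}\label{prop:four}
For $n=4$, the functor $F$ identifies two inequivalent parallel $4$-cells. It is therefore not a Morita equivalence, it has no retraction, and the theory $\Bord_4^{\sm}\to(\Bord_4^{\sm})^\natural$ does not extend to $\Bord_4^{\tp}$.
\end{prop}
\begin{proof}
By \cite{Akb}, there is a compact contractible smooth $4$-manifold $W$ with a homeomorphism $h$, smooth near $\partial W$, whose restriction to $\partial W$ extends to no diffeomorphism. Let $\phi$ be a smooth framing of $W$. The framing $h^*\phi$ is smooth near the boundary. Since $W/\partial W\simeq S^4$, the obstruction to deforming it to a smooth framing $\phi'$, relative to the boundary, lies in $\pi_4(\Top(4)/O(4))$. This group vanishes \cite[\S8.7]{FQ}.

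Consider $(W,\phi)$ with its boundary parametrized by the identity, and $(W,\phi')$ with its boundary parametrized by $h$. These are parallel smooth $4$-cells from $\emptyset$ to $\partial W$. They are not equivalent, but $h$ identifies their images under $F$. The remaining assertions follow, because a Morita equivalence induces equivalences on the spaces of $4$-cells with given boundary.
\end{proof}

\begin{prop}\label{prop:incomplete}
For $n\geq5$, there is no functor $R:\Bord_n^{\tp}\to\Bord_n^{\sm}$ with $RF\simeq\id$.
\end{prop}
\begin{proof}
Let $W$ be $E_8\#E_8$ with an open ball removed. The Kirby--Siebenmann invariant of $E_8\#E_8$ vanishes, so its tangent microbundle, stabilized to rank $n$, reduces to a vector bundle. This bundle is trivial over $W$, which is spin and homotopy equivalent to a wedge of $2$-spheres. So $W$ is a topological $4$-cell from $\emptyset$ to a smoothly framed $S^3$. Let $H^{\sm}\to H^{\tp}$ be the functor between the hom-categories of $4$-cells with this boundary.

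We use the product structure theorem \cite[Essay I, \S\S4--5]{KS}. It states that, for $\dim N\geq5$, a smooth structure on $N\times\Rb^m$ which is a product near the boundary is isotopic, relative to the boundary, to a product structure. In the proof of theorem \ref{theo:comparison}, we can therefore take the slice to be the cell itself when $j\geq5$. So $H^{\sm}\to H^{\tp}$ is fully faithful. Applied to $N=W\times\Rb$, the same theorem shows that $W$ is a retract of an object of $H^{\sm}$, as explained in the introduction.

Suppose that $R$ exists. On $H^{\tp}$, it is fully faithful on the objects of $H^{\sm}$, and hence on their retracts. The cells $W$ and $FRW$ have equivalent images under $R$, so $W\simeq FRW$.

Equivalent cells are homotopy equivalent relative to the boundary. This follows by descending induction on the dimension: an invertible bordism gives an invertible cospan of spaces, and the legs of such a cospan are equivalences. Capping off $RW$, we obtain a closed simply connected smooth $4$-manifold with intersection form $E_8\oplus E_8$. This contradicts Donaldson's theorem \cite{Don}.
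\end{proof}

\section{Application II: Field theories on topological manifolds}

\subsection{Locality}

We fix an open cover $(U_\alpha)$ of $X$. For a finite nonempty set $\sigma$ of indices, we write $U_\sigma:=\bigcap_{\alpha\in\sigma}U_\alpha$. This subsection and the next one prove the following theorem, which holds for every $n$, including $n=4$.

\begin{theorem}\label{theo:locality}
The map $\operatorname{colim}_\sigma|T^{U_\sigma}|\to|T^X|$ is a Segal equivalence.
\end{theorem}

\begin{definition}
Consider a family $M$ over $S$. A subset of $M$ is \emph{small} if its image in $X$ lies in one of the $U_\alpha$. Let $Q$ be a product of compact intervals, possibly degenerate, with $\{s\}\times Q\subset O$. We write $M(s,Q)$ for the part of $M$ over $\{s\}\times Q$.

The pair $(s,Q)$ is \emph{$0$-decomposable} if $M(s,Q)$ is a finite disjoint union of small compact sets. For $l\geq1$, it is \emph{$l$-decomposable} if $Q$ can be cut into $(l-1)$-decomposable boxes by finitely many hyperplanes $x_l=a$, such that $M$ is $l$-cylindrical at the points of $\{s\}\times Q$ lying on these hyperplanes.
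\end{definition}

An induction on $l$, using properness, shows that $l$-decomposability passes to sub-boxes. It also passes to all pairs close to $(s,Q)$, with the same hyperplanes. Moreover, these hyperplanes can be moved slightly.

\begin{construction}
We define subdiagrams
$$K_{-1}\subset K_0\subset\dots\subset K_n=A_n\subset\dots\subset A_0\subset A_{-1}:=T^X$$
by the following conditions, required for every $s$.
\begin{enumerate}
\item In $K_{-1}$, the set $M(s,B_s)$ is small.
\item In $K_l$, for $l\geq0$, the pair $(s,B_s)$ is $l$-decomposable.
\item In $A_l$, for $l\geq0$, the pair $(s,B_{s,\leq l}\times\{y\})$ is $l$-decomposable for every $y\in B_{s,>l}$.
\end{enumerate}
\end{construction}

\begin{lemma}\label{lemma:gamma}
The map $|K_{-1}|\to|K_0|$ is a Segal equivalence.
\end{lemma}
\begin{proof}
We use lemma \ref{lemma:stalks} in the variable $\Fin$. Fix $p$, a stalk, and the germ of a grid. A germ of a family is the disjoint union of its finitely many components. Let $\mathcal K$ be the simplicial complex whose vertices are the small connected germs, and whose simplices are the finite sets of pairwise disjoint ones. The value of $K_0$ at $\langle m\rangle$ is the set of possibly empty simplices of $\mathcal K$ with vertices labelled by $\{1,\dots,m\}$. The diagram $K_{-1}$ comes in the same way from a subcomplex with the same vertices.

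Adding a simplex with $r\geq2$ vertices attaches the diagram corepresented by $\langle r\rangle$, along the subdiagram of maps which send at least one of $1,\dots,r$ to the base point. Mapping this inclusion into a Segal diagram $D$ gives
$$D(\langle1\rangle)^r\longrightarrow\lim_{I\subsetneq\{1,\dots,r\}}D(\langle1\rangle)^I,$$
which is an equivalence since $r\geq2$.
\end{proof}

\begin{lemma}\label{lemma:necklace}
For $1\le l\le n$, the map $|K_{l-1}|\to|K_l|$ is a Segal equivalence.
\end{lemma}
\begin{proof}
Fix all the degrees except $p_l$, and pass to the stalk at a point $s$. We obtain simplicial sets $K\subset K'$ with the same vertices. By \cite[\S4]{DS}, the mapping spaces of their rigidifications are described by flagged necklaces of nondegenerate simplices. Germs can be glued along cuts, and decomposability passes to sub-boxes. The mapping space of $K'$ between two vertices is therefore the nerve of the following poset $E'$.

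An element is a germ of a bordism between the two vertices, together with a finite chain of germs of $l$-cuts going from one end to the other, such that the boxes between consecutive cuts are $l$-decomposable. The order is inclusion of chains, for a fixed bordism. The mapping space of $K$ is the nerve of the subposet $E$ where these boxes are $(l-1)$-decomposable.

Consider finitely many chains of $E'$ on one bordism. Choose a finite set $\Gamma$ of constant $l$-cuts which divides all of their boxes into $(l-1)$-decomposable ones. We move $\Gamma$ so that it avoids the values at $s$ of the cuts in these chains. For each of the chains $c$, the set $c\cup\Gamma$ is then a chain, and it belongs to $E$. The relation $c\leq c\cup\Gamma$ is a homotopy which moves our finite subposet into $E$, and keeps in $E$ what was already there. So $E\to E'$ is a weak equivalence.

Thus $K\to K'$ is a categorical equivalence which is bijective on vertices. The Segal localization does not change the space of vertices, and its completion is the $\infty$-category presented by the simplicial set \cite{JT}. The induced map of Segal spaces is then fully faithful and an equivalence on vertices, hence an equivalence. We conclude with lemma \ref{lemma:stalks}.
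\end{proof}

\subsection{Construction of cuts}

The next proposition takes the place of Sard's theorem.

\begin{prop}\label{prop:cuts}
For $0\leq l\leq n$, the map $|A_l|\to|A_{l-1}|$ is an equivalence in each degree.
\end{prop}

We fix $l$ and an element of $T^X$ over $S$, with box $B$. An \emph{isotopy} will be a deformation over $S$ of the embedding of $M$ in $S\times\Rb^n\times\Rb^\infty$, defined near the box. It carries along the tangential structure and the labels, and it does not move the grid. Its size is measured in the uniform norm.

\begin{definition}
A \emph{guard} consists of compact sets $\Sigma_1,\dots,\Sigma_l\subset B$ such that $M$ is $j$-cylindrical on $\Sigma_j$, and such that $x_l$ takes finitely many values on $\Sigma_l$. For $l=0$ it is empty. An isotopy is \emph{safe} if the resulting family over $S\times[0,1]$ is $j$-cylindrical on $\Sigma_j\times[0,1]$ for $j\leq l$, and on the $j$-cuts for all $j$.

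We let $u$ be the coordinate $x_l$ if $l\geq1$, and one of the coordinates $w_i$ if $l=0$. Let $y\in B_{s,>l}$. A number $a$ is a \emph{wall at $(s,y)$} in the following cases:
\begin{enumerate}
\item $l\geq 1$, and $M$ is $l$-cylindrical on $\{s\}\times B_{s,<l}\times\{a\}\times\{y\}$;
\item $l=0$, and $u$ does not take the value $a$ on $M(s,\{y\})$.
\end{enumerate}
\end{definition}

The following remark lets us replace homotopies by isotopies.

\begin{remark}\label{rem:double}
Let $\iota$ be an embedding of a space in a Euclidean space, and let $\lambda\geq0$ be a continuous function on it. A map which is injective on the zero set of $\lambda$ becomes injective when we add the coordinates $(\lambda,\lambda\iota)$. We can thus remove double points, relative to a closed set on which there are none, by adding arbitrarily small new coordinates in $\Rb^\infty$.
\end{remark}

\begin{lemma}\label{lemma:wall}
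Fix a guard, a point $s\in S$ and an open interval $J$. If $l\geq1$, assume that $J$ lies in the $l$-th side of $B_s$. Over a neighbourhood of $s$, there is an arbitrarily small safe isotopy, supported in $\{u\in J\}$ and preserving this set, after which a finite subset of $J$ contains a wall at $(s',y)$ for every $s'$ near $s$ and every $y\in B_{s',>l}$.
\end{lemma}
\begin{proof}
All the required properties are open conditions on compact sets, so it is enough to obtain them at the points lying over $s$.

For $j<l$, let $\Sigma'_j$ be the closed $\delta$-neighbourhood, in $B_s$, of the part over $s$ of $\Sigma_j$ and of the $j$-cuts. We take $\delta$ as small as we wish, and such that $M$ is $j$-cylindrical on $\Sigma'_j$. Choose disjoint closed intervals $J_0,\dots,J_{n-l}$ in $J$. If $l\geq1$, we ask that they avoid the values of $x_l$ on $\Sigma_l$ and the numbers $t^l_i(s)$. For $j>l$, choose a finite subset $\Lambda_j$ of the $j$-th side of $B_s$ which contains all the $t^j_i(s)$ and whose gaps are shorter than $\delta$. Set $\Lambda:=\prod_{j>l}\Lambda_j$.

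\medskip
\noindent\textbf{Step 1. We make a point $a_i$ of the interior of each $J_i$ a wall at $(s,y)$, for all $y\in\Lambda$.}
Fix $i$ and $y$. Let $r$ be the least index $r>l$ such that $y_r$ is the value at $s$ of an $r$-cut. Along this cut, $M$ is a cylinder whose cross-section $N$ is a family of $(r-1)$-manifolds. If there is no such index, we put $r:=n+1$ and $N:=M$.

We will construct an isotopy $e_\tau$ of $N$. For $r\leq n$, it extends to $M$ as $e_{\tau\beta(x_r)}\times\id$, where $\beta$ is a bump function equal to $1$ near $y_r$ and with very small support. This extension is independent of $x_r$ near the cut, and independent of $x_{r+1},\dots,x_n$ everywhere. So it preserves the conditions on the $j$-cuts for $j\geq r$.

\textbf{Case $l\geq1$.} Let $a_i$ be the midpoint of $J_i$. Set
$$g:=(x_l,\dots,x_{r-1}):N\to\Rb^{r-l},\qquad z:=(a_i,y_{l+1},\dots,y_{r-1}).$$
Let $C\subset N_s$ be the part lying over the projections to $\Rb^{r-1}$ of the sets $\Sigma'_j\cap\{x_r=y_r\}$, for $j<l$. (If $r=n+1$, we use the $\Sigma'_j$ themselves.) Near $C$, the family $N$ is the product of a submersion over $S$ with an open subset of $\Rb^{r-l}$.

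We apply \ref{T2} first to this submersion and then to $N$. We obtain a product chart for $N\to S$ around the part of $g^{-1}(z)$ over $\{s\}\times B_{s,<l}$, which commutes with the translations of $\Rb^{r-l}$ near $C$. We next apply \ref{T1} to $g$ on $N_s$, relative to $C$, and carry the result to the nearby fibres by this chart. After this small change of $g$, there is an open embedding
$$N_0\times V\times V'\longrightarrow N$$
on which $(\pi,g)$ is the projection to a neighbourhood $V\times V'$ of $(s,z)$. Its image contains the part of $g^{-1}(z)$ over $\{s\}\times B_{s,<l}$, and it commutes with translations near $C$.

The other coordinates, namely $x_1,\dots,x_{l-1}$ and the $w_k$, are independent of $V'$ near $C$. By linear interpolation we make them independent of $V'$ near all of $N_0\times\{(s,z)\}$. We join the old map to the new one by a linear homotopy. Finally, we apply remark \ref{rem:double}, first to the cross-section $N_0\times V$ and then to the rest of the homotopy. The result is an isotopy, constant near $C$, after which $a_i$ is a wall at $(s,y)$.

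\textbf{Case $l=0$.} Set $g:=(x_1,\dots,x_{r-1})$ and $z:=(y_1,\dots,y_{r-1})$. By \ref{T1}, a small change of $g$, supported in $\{u\in J\}$, makes $g$ transverse to $z$ near the part of $N_s$ where $u\in J_i$. We extend this change to the nearby fibres, and apply remark \ref{rem:double}. The preimage of $z$ in this part is now finite. When all $y\in\Lambda$ have been treated, we choose $a_i$ different from the values of $u$ on these finite sets.

In both cases, the modification depends only on $i$ and on $(y_{l+1},\dots,y_r)$, and we perform it once for each of these. The supports can be taken as close as we wish to the sets $g^{-1}(z)$, intersected with $\{u\in J_i\}$. They are then pairwise disjoint, and they avoid $\Sigma_l$ and the $j$-cuts for $l\leq j<r$. The resulting isotopy is safe, and constant near the $\Sigma'_j$.

\medskip
\noindent\textbf{Step 2. We expand these walls.}
There is $\rho>0$ such that each $a_i$ is a wall at $(s,y)$ for all $y$ within $\rho$ of $\Lambda$. In each gap of $\Lambda_j$, choose $n-l+1$ disjoint closed intervals, numbered from $0$ to $n-l$. Let $E_{ij}$ be the union of those with number $i$. Let $h_{ij}$ be an increasing homeomorphism of $\Rb$ which is the identity outside the gaps, and which sends into $E_{ij}$ the points of the gaps at distance at least $\rho$ from $\Lambda_j$. Let $\beta_i$ be a bump function supported in $J_i$ and equal to $1$ near $a_i$. We apply the ambient isotopy
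$$x_j\longmapsto x_j+\tau\sum_i\beta_i(u)\,\big(h_{ij}(x_j)-x_j\big),\qquad j>l,$$
which leaves the other coordinates unchanged.

The new $x_j$ depends only on $x_j$ and $u$. So, for every $k$, the isotopy permutes the affine subspaces parallel to the directions $x_k,\dots,x_n$, and sends $k$-cylinders to $k$-cylinders. It moves points by less than $\delta$. Over $s$, it preserves the box and the $j$-cuts for $j>l$, and it is constant near $\Sigma_l$ and near the $l$-cuts. It is therefore safe.

After this isotopy, $a_i$ is a wall at $(s,y)$ as soon as $y_j\notin E_{ij}$ for all $j$. Each of the $n-l$ coordinates of $y$ excludes at most one of the $n-l+1$ indices $i$. So one of the $a_i$ is a wall at $(s,y)$.
\end{proof}

To pass from one parameter to all of them, we use different values of $u$ over different open sets, as in \cite{GMTW}.

\begin{lemma}\label{lemma:walls}
Fix a guard, a compact set $Z\subset S$ and $\varepsilon>0$. There is an arbitrarily small safe isotopy after which, for $s\in Z$ and $y\in B_{s,>l}$, every interval of length $\varepsilon$ contains a wall at $(s,y)$. For $l\geq1$, we only consider intervals in the $l$-th side of $B_s$.
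\end{lemma}
\begin{proof}
Let $d:=\dim S$. Choose a locally finite collection of open intervals with disjoint closures, coloured with $d+1$ colours, such that every interval of length $\varepsilon/2$ contains one of each colour.

Fix $s\in Z$ and a colour. Apply lemma \ref{lemma:wall} to each interval of this colour which lies in the $l$-th side of $B_s$ or, if $l=0$, which meets the range of $u$ on $M(s,B_s)$. These isotopies have disjoint supports. Together they give the desired conclusion over a neighbourhood $V_s$ of $s$, which we take to be the same for all colours.

The cover $(V_s)$ of $Z$ has a finite open refinement which is the union of $d+1$ families of pairwise disjoint sets. We give one colour to each family. Over a member contained in $V_s$, we run the isotopy attached to $s$ and to its colour, for a time given by a compactly supported function of the parameter. We choose these functions so that at least one of them equals $1$ near each point of $Z$. Two of these isotopies take place either over disjoint sets of parameters or over disjoint ranges of $u$. So they combine into a safe isotopy, which has the required property.
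\end{proof}

\begin{proof}[Proof of proposition \ref{prop:cuts}]
We check \ref{S2}. Suppose that our element lies in $A_{l-1}$, and lies in $A_l$ near a closed set $Y$ whose complement has compact closure $Z$. Let $Z'$ be a compact neighbourhood of $Z\cap Y$ in $Z$ over which the element lies in $A_l$. We will find an isotopy which stays in $A_{l-1}$ over $Z$, stays in $A_l$ over $Z'$, and ends in $A_l$ over $Z$. It is then enough to run it for a time which is $0$ near $Y$ and $1$ on $Z\smallsetminus Z'$.

Note first that a compact family of $0$-decomposable pairs remains so under any small enough isotopy. Indeed, the new set $M(s,Q)$ is contained in the old set $M(s,Q^+)$, for a slightly larger box $Q^+$.

\textbf{Case $l\geq1$.} By compactness, there is $\varepsilon>0$ such that, for $s\in Z$, each sub-box $B_{s,<l}\times I\times\{y\}$ with $I$ of length at most $\varepsilon$ is $(l-1)$-decomposable. These boxes form a compact family. So do the $l$-decomposable boxes $B_{s,\leq l}\times\{y\}$ with $s\in Z'$. Finitely many systems of hyperplanes therefore suffice to decompose all of them. The points at which these decompositions need $M$ to be cylindrical lie in a guard.

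A small enough safe isotopy preserves all these decompositions. We take the one given by lemma \ref{lemma:walls}. At its end, for $s\in Z$, the walls cut each box $B_{s,\leq l}\times\{y\}$ into $(l-1)$-decomposable boxes.

\textbf{Case $l=0$.} The part of $M$ over $Z$ and over a compact neighbourhood of the box is compact, so it involves only finitely many coordinates $w_1,\dots,w_c$. Choose $\varepsilon$ such that its subsets which lie in one fibre of $\pi$ and have diameter at most $3\varepsilon$ are small. We apply lemma \ref{lemma:walls} successively with $u=w_1,\dots,w_c$. These isotopies do not change $w_1,\dots,w_c$. By compactness, each of them can be taken so small that it keeps an $\varepsilon$-dense set of walls for the previous coordinates.

At the end, each $M(s,\{y\})$ is a finite disjoint union of compact sets on which every $w_i$, for $i\leq c$, varies by at most $\varepsilon$. If the total isotopy has size less than $\varepsilon$, these sets had diameter at most $3\varepsilon$ in the original embedding, so they are small.
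\end{proof}

\begin{proof}[Proof of theorem \ref{theo:locality}]
In each degree, $K_{-1}$ is the union of the subsheaves $T^{U_\alpha}$, whose intersections are the $T^{U_\sigma}$. It is thus their homotopy colimit, as we see on stalks. By \ref{S1}, we get $\operatorname{colim}_\sigma|T^{U_\sigma}|\simeq|K_{-1}|$. The map $|K_{-1}|\to|K_n|$ is a Segal equivalence by lemmas \ref{lemma:gamma} and \ref{lemma:necklace}. The map $|K_n|\to|T^X|$ is an equivalence by proposition \ref{prop:cuts}.
\end{proof}

\subsection{The classification}

Let $P\to X$ be a principal $\Top(n)$-bundle over a space with the homotopy type of a CW complex, and let $\zeta:=P\times_{\Top(n)}\Rb^n$. We write $\Map_{\Top(n)}$ for the derived space of equivariant maps.

\begin{prop}\label{prop:fixed}
For every $n$ and every symmetric monoidal $n$-category $C$, there is a natural equivalence
$$\Map^\otimes(\Bord_n^X,C)\simeq\Map_{\Top(n)}\big(P,\Map^\otimes(\Bord_n^{\tp},C)\big).$$
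\end{prop}
\begin{proof}
A point of $P$ is a bundle map from $\Rb^n$ to $\zeta$. Composing framings with it defines a $\Top(n)$-invariant map $P\times T^{\tp}\to T^X$. This gives a map from the left hand side to the right hand side, natural in $C$ and in the bundle.

Both sides send homotopy equivalences of bases to equivalences. For the left hand side, this follows from proposition \ref{prop:cells}. The map is an equivalence when $X$ is empty or a point, and hence when $X$ is contractible.

In general, we may assume that $X$ is a simplicial complex. Cover it by the open stars of its vertices, so that each $U_\sigma$ is empty or contractible. Each side is the limit of its values on the $U_\sigma$. For the left hand side this is theorem \ref{theo:locality}. For the right hand side, it holds because $P$ is the homotopy colimit of its restrictions to the $U_\sigma$.
\end{proof}

\begin{theorem}\label{theo:main}
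Let $n\neq4$, and let $C$ be a Karoubian symmetric monoidal $n$-category. The action of $O(n)$ on $\mathcal Z(C)$ extends naturally to $\Top(n)$, and
$$\Map^\otimes(\Bord_n^X,C)\simeq\Map_{\Top(n)}(P,\mathcal Z(C)).$$
In particular, the space of theories on all topological $n$-manifolds is $\mathcal Z(C)^{h\Top(n)}$.
\end{theorem}
\begin{proof}
By theorem \ref{theo:comparison} and corollary \ref{cor:monoidal}, restriction along $F$ is an equivalence
$$\Map^\otimes(\Bord_n^{\tp},C)\to\mathcal Z(C).$$
It is $O(n)$-equivariant, and $\Top(n)$ acts on its source. We transport this action and apply proposition \ref{prop:fixed}. The last assertion is the case of the universal bundle. There $P$ is contractible, and so are the spaces of structures in proposition \ref{prop:cells}.
\end{proof}

\begin{remark}
For $n\neq4$, the proof gives an action of $\Top(n)$ on $(\Bord_n^{\sm})^\natural$. We do not determine whether this is the whole group of its symmetric monoidal automorphisms.
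\end{remark}

\appendix

\section{Technical results}\label{appendix}

\subsection{The Segal conditions}

In a fixed degree, we may assume that the cuts are distinct and constant without changing the homotopy type. Indeed, being cylindrical is an open condition, so the cuts can be moved apart. They can then be brought to fixed positions by a contractible choice of reparametrization of each coordinate.

\begin{lemma}\label{lemma:lifting}
Fix distinct constant cuts. Let $D$ be a union of cuts which contains all the $j$-cuts for $j<l$ whenever it contains an $l$-cut. Restriction from germs along the box to germs along $D$ has the concordance lifting property.
\end{lemma}
\begin{proof}
Let $N_\tau$ be a concordance starting at the germ of $M$ along $D$. For each cut $c$ of $D$, choose a bump function $\beta_c$ of the parameter and of the coordinate normal to $c$, equal to $1$ near $c$ and supported in a thin collar. Put $\beta:=1-\prod_c(1-\beta_c)$. Define $M_\tau$ to have, over a point $x$, the fibre of $N_{\tau\beta(x)}$ if $\beta(x)>0$, and the fibre of $M$ otherwise.

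Near a given point, let $l$ be the least index such that $\beta$ depends on $x_l$. The concordance is $l$-cylindrical there. So $M_\tau$ is locally a pullback of its cross-section, and is a family of manifolds. Near a cut of $D$ we have $\beta=1$. Near an $l$-cut which is not in $D$, the function $\beta$ is independent of $x_l,\dots,x_n$. Hence $M_\tau$ is cylindrical on all cuts. The tangential structure extends by the covering homotopy theorem for microbundles.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:cells}]
Germs glue, so the Segal condition in direction $l$ holds strictly. The germ of $M$ along an $l$-cut determines its germ along the cuts of smaller index, because $M$ is cylindrical there. Only the tangential structure has to be extended. By lemma \ref{lemma:lifting}, restriction to an $l$-cut therefore lifts concordances, and \ref{S3} gives the Segal condition for $|T^X|$.

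If $p_l=0$, the family is $l$-cylindrical on the whole box. The cuts of larger index can then be moved freely onto the first one, which proves that $|T^X|$ is constant in $p_{l+1},\dots,p_n$. The Segal condition in $\Fin$ holds because families with different labels can be made disjoint using new coordinates of $\Rb^\infty$.

Consider the degree $(1,\dots,1,0,\dots,0)$, with $j$ ones. By induction on $j$, lemma \ref{lemma:lifting} identifies the space of boundaries of $j$-cells with the space of germs along the boundary of the $j$-cube. It also shows that the fibres of the restriction to this boundary are homotopy fibres. A fibre consists of families of compact $j$-manifolds with the given collared boundary, embedded in $[0,1]^j\times\Rb^\infty$ and equipped with a structure. These families are fibre bundles by \ref{T2}. The space of embeddings relative to the boundary is weakly contractible, by convexity and remark \ref{rem:double}. This gives the stated description.

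The same arguments apply to smooth families, with Ehresmann's theorem in place of \ref{T2}.
\end{proof}

\end{document}
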